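\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\Vp}{V^{\mathrm{pr}}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\AJ}{\mathrm{AJ}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\res}{\mathrm{res}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
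\newtheorem{remark}{Remark}

\begin{document}
\title{Ceresa cycles and Bloch--Kato Selmer groups of plane quartics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Bloch--Kato conjecture on the image of the $2$-adic Abel--Jacobi map, in every codimension, for the Jacobians of a set of plane quartics over $\Q$ which is Zariski dense in the moduli space of genus $3$ curves. These Jacobians have open $2$-adic Galois image, and the Ceresa cycle spans the Selmer group of their primitive third cohomology. The proof is an unconditional descent in the deformation of the $E_7$ singularity, and uses no automorphic forms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The subject of this paper is the problem of deciding which Galois cohomology classes come from algebraic cycles. A smooth projective variety $X/\Q$ has $p$-adic Abel--Jacobi maps
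\[
\AJ^i:\CH^i(X)_{\hom}\otimes\Q_p\to H^1(\Q,H^{2i-1}(X_{\overline\Q},\Q_p(i))),
\]
and Bloch and Kato predict that the image is cut out by local conditions.

\begin{conjecture}[{part of \cite[Conjecture 5.3]{BK}}]\label{conj}
The image of $\AJ^i$ is the Selmer group $H^1_f(\Q,H^{2i-1}(X_{\overline\Q},\Q_p(i)))$.
\end{conjecture}

For divisors and zero-cycles this amounts to finiteness of the $p$-primary Tate--Shafarevich group of an abelian variety. The classical test case beyond these is the Jacobian $J$ of a genus $3$ curve $C$. Here
\[
H^3(J_{\overline\Q},\Q_p(2))\simeq V_pJ\oplus\Vp,
\]
with $\Vp$ of dimension $14$, and the Ceresa cycle $[C]-[-1]_*[C]$ gives a class $\kappa(C)\in H^1_f(\Q,\Vp)$ which is independent of the base point used to embed $C$ in $J$. To verify Conjecture \ref{conj} one needs an upper bound for this Selmer group. We obtain the best possible bound for a dense set of curves.

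\begin{theorem}\label{thm}
Let $p=2$. There is a set of smooth plane quartics $C/\Q$, Zariski dense in the moduli space $\mathcal M_3$, whose Jacobians $J$ have the following properties.
\begin{enumerate}
\item The Galois image in $\GSp(T_2J)$ is open. In particular $\End(J_{\overline\Q})=\Z$.
\item $H^1_f(\Q,\Vp)$ has dimension one, and is spanned by $\kappa(C)$. The Bloch--Kato Tate--Shafarevich group of the lattice $\Vp\cap H^3(J_{\overline\Q},\Z_2(2))$ is zero.
\item $J(\Q)$ has rank one and $\Sha(J)[2]=0$.
\item Conjecture \ref{conj} holds for $J$, for every $i$.
\end{enumerate}
\end{theorem}

To our knowledge, Conjecture \ref{conj} for $i=2$ was not previously known, at any prime, for any abelian threefold with open Galois image.

\subsection{Relation to earlier work on Ceresa cycles}
Ceresa \cite{Cer} showed that his cycle is not algebraically trivial for a very general curve. Bloch \cite{Blo} and Buhler, Schoen and Top \cite{BST} used it to test the Beilinson--Bloch conjectures on special quartics. More recently, non-vanishing has been established for many curves over number fields, for instance by Laga and Shnidman \cite{LS}, Gao and Zhang \cite{GZ}, and Shnidman and Sweeting \cite{SS}. These results bound groups of cycles from below.

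Upper bounds for Selmer groups of higher codimension cycles have mostly come from Euler systems on Shimura varieties, as in \cite{Nek} and \cite{LTXZZ}. No such construction is available for a general plane quartic. In even degree, Dogra \cite{Dog1,Dog2} bounds $H^1_f(\Q,\wedge^2V_2J)$ for hyperelliptic Jacobians by $2$-descent. In \cite{Dog2} the local conditions come from a boundary map, written as the cup product with the class of the representation modulo $4$. Proposition \ref{prop:nodal} below applies that technique to $\Vp$.

\subsection{Relation to Swinnerton-Dyer's method}
The idea of controlling Selmer groups in a pencil, by making the factors of the discriminant prime up to prescribed divisors, is due to Swinnerton-Dyer \cite{SD} and was developed in \cite{CTSSD}. Harpaz, Skorobogatov and Wittenberg \cite{HSW} observed that for linear factors the theorem of Green, Tao and Ziegler can replace Schinzel's hypothesis. Koymans and Pagano \cite{KP} and Zywina \cite{Zyw} combined $2$-descent with additive combinatorics to construct elliptic curves of prescribed rank. Lowering a Selmer rank with auxiliary primes is also the method of Mazur and Rubin \cite{MR}.

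Three further points need attention for $\Vp$. We have no explicit description of the local condition at $2$, so we use only its self-duality and its continuity in families. A nodal prime cannot change the parity of one of our two Selmer groups, so we use a prime where the curve has three nodes. Finally, the two groups must be reduced independently. We do this by adding auxiliary primes in chains, whose Legendre symbols realise products of monodromy operators (Lemma \ref{lem:kill}).

\subsection{Notation}
If $M$ is an $\F_2$-vector space with trivial Galois action, we identify $H^1(F,M)$ with $F^\times\otimes M$. For a finite set $S\ni\infty$ of places of $\Q$, let $H_S$ be the group of $S$-units modulo squares. At an odd prime $v$, the letter $u$ denotes a non-square unit, and $\val_v:\Q_v^\times\otimes M\to M$ is the valuation.

The Hilbert symbol $(\, ,)_v$ takes values in $\F_2$. For $m\in M$ and $A\in\End(M)$ we extend it by
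\[
(f\otimes m,g)_v=(f,g)_v\,m,\qquad (f\otimes A,g\otimes m)_v=(f,g)_v\,Am.
\]
If $M$ has a perfect alternating pairing $\langle\, ,\rangle$, the local Tate pairing is given by $\langle f\otimes m,g\otimes n\rangle_v=(f,g)_v\langle m,n\rangle$, and is alternating. A subspace is \emph{Lagrangian} if it equals its annihilator.

\section{A review of Selmer groups and the $E_7$ family}

\subsection{Two lattices}
Let $J$ be a principally polarised abelian threefold in characteristic zero whose $2$-torsion is rational. Put $T=T_2J$, so that $H^3(\overline J,\Z_2(2))\simeq\wedge^3T(-1)$. This lattice has a perfect alternating pairing $\langle\, ,\rangle$ with values in $\Z_2(1)$. The Weil pairing gives a class $\theta\in\wedge^2T(-1)$ and a surjective contraction $\iota:\wedge^3T(-1)\to T$, with $\iota(\theta\wedge x)=2x$. Define
\[
\Lambda_2=\Ker(\iota),\qquad \Lambda_1=\{x-\tfrac12\theta\wedge\iota(x):x\in\wedge^3T(-1)\}.
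\]
These are dual lattices in $\Vp$.

Suppose $T=T_1\perp T_2\perp T_3$ with each $T_i$ of rank two, and write $\theta=\sum\theta_i$. Identify $x\in T_i$ with $\frac12x\wedge(\theta_{i+1}-\theta_{i+2})$, with indices modulo $3$. Then
\begin{equation}\label{eq:split}
\Lambda_1=(T_1\otimes T_2\otimes T_3)(-1)\oplus T,\qquad
\Lambda_2=(T_1\otimes T_2\otimes T_3)(-1)\oplus 2T.
\end{equation}
For $j=0,1,2$ we consider the pairs of lattices
\[
(\Lambda_j,\Lambda_j')=(T,2T),\quad(\Lambda_1,\Lambda_2),\quad(\Lambda_2,2\Lambda_1),
\]
and put $M_j=\Lambda_j/\Lambda_j'$. Canonically,
\[
M_0=M_1=J[2],\qquad M_2=\Ker(\wedge^3J[2]\to J[2])/(\theta\wedge J[2]).
\]
In terms of \eqref{eq:split}, $M_2=P_1\otimes P_2\otimes P_3$, where $P_i=T_i/2T_i$. In each case $\Lambda_j'$ is the dual of $\Lambda_j$ for a multiple of the pairing, so $M_j$ has a perfect alternating pairing. This is the Weil pairing for $j=0,1$, and the tensor product pairing for $j=2$.

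Since $\Lambda_1$ is a quotient of $\wedge^3T(-1)$ and $\Lambda_2$ is a saturated sublattice, Galois acts trivially on $\Lambda_j/2\Lambda_j$ and on $\Lambda_j'/2\Lambda_j'$. We drop the index $j$ in statements which hold for all $j$, and then write $V=\Lambda\otimes\Q_2$.

\subsection{The descent}
Over $\Q$ or $\Q_v$, let $H^1_f(\Lambda)$ be the preimage of $H^1_f(V)$, and let $H^1_f(V/\Lambda)$ be the image of $H^1_f(V)$. Define
\[
\cL^{(j)}_v=\mathrm{Im}(H^1_f(\Q_v,\Lambda_j)\to H^1(\Q_v,M_j)).
\]
Let $\Sel^{(j)}\subset H^1(\Q,M_j)$ be the Selmer group for these conditions. Thus $\Sel^{(0)}$ is the usual $2$-Selmer group of $J$. The group $\Sha(\Lambda)$ consists of the classes in $H^1(\Q,V/\Lambda)$ which lie in $H^1_f$ at every place, modulo $H^1_f(\Q,V/\Lambda)$.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item If $v\neq2$ then $H^1(\Q_v,V)=0$. Moreover $H^1_f(\Q_2,V)=H^1_g(\Q_2,V)$.
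\item $\cL_v$ is the preimage of $H^1_f(\Q_v,V/\Lambda')$, and is Lagrangian.
\item If $v$ is odd and $T$ is unramified, then $\cL_v=u\otimes M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is clear at $\infty$. At a finite place the Weil--Deligne representation of $V_2J$ is pure of weight $-1$ \cite{SGA7,CI}, and so the same holds for $V$. Hence $H^0(\Q_v,V)=0$ and $D_{\mathrm{cris}}(V)^{\varphi=1}=0$. As $V\simeq V^*(1)$, part (1) follows from local duality, the Euler characteristic formula and \cite[Corollary 3.8.4]{BK}.

The first claim of (2) follows by comparing the cohomology sequences of $\Lambda'\to\Lambda\to M$ and $\Lambda'\to V\to V/\Lambda'$, since $H^1_f(\Lambda)$ contains all torsion classes. The second follows because $H^1_f(\Lambda)$ and $H^1_f(V/\Lambda')$ are exact annihilators, by \cite[Proposition 3.8]{BK} and by Tate duality at $\infty$. In (3), every class in $H^1(\Q_v,\Lambda)$ is torsion, so vanishes on inertia. Thus $\cL_v\subset u\otimes M$, and the dimensions agree.
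\end{proof}

Abel--Jacobi classes lie in $H^1_g$ \cite[Theorem B]{NN}, so by (1) they lie in $H^1_f$.

\begin{lemma}\label{lem:descent}
Suppose $H^1_f(\Q,\Vp)\neq0$ and $\dim\Sel^{(1)}+\dim\Sel^{(2)}\leq15$. Then $\dim H^1_f(\Q,\Vp)=1$ and $\Sha(\Lambda_1)=\Sha(\Lambda_2)=0$.
\end{lemma}
\begin{proof}
Let $r=\dim H^1_f(\Q,\Vp)$. The finitely generated $\Z_2$-module $H^1_f(\Q,\Lambda_1)$ has rank $r$. Its torsion subgroup is $H^0(\Q,\Vp/\Lambda_1)$, whose $2$-torsion has dimension $14$. The cokernel of $H^1_f(\Q,\Lambda_j')\to H^1_f(\Q,\Lambda_j)$ injects into $\Sel^{(j)}$. Using $2\Lambda_1\subset\Lambda_2\subset\Lambda_1$ we obtain
\[
r+14=\dim H^1_f(\Q,\Lambda_1)/2\leq\dim\Sel^{(1)}+\dim\Sel^{(2)}.
\]
Hence $r=1$, and $H^1_f(\Q,\Lambda_j)\to\Sel^{(j)}$ is onto for $j=1,2$.

An element of the kernel of $\Sha(\Lambda_j')\to\Sha(\Lambda_j)$ has a representative coming from $H^1(\Q,M_j)$. By Lemma \ref{lem:local}(2) it comes from $\Sel^{(j)}$, hence from $H^1_f(\Q,\Lambda_j)$, so it is zero. Multiplication by $2$ is therefore injective on the $2$-primary torsion groups $\Sha(\Lambda_j)$.
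\end{proof}

\subsection{The family}
Let $\ft$ be the split Cartan algebra of type $E_7$ over $\Q$, with Weyl group $W$. We use the simple roots as integral coordinates on $\ft$. They are numbered so that $\alpha_1,\alpha_3,\alpha_4,\alpha_5,\alpha_6,\alpha_7$ form a chain and $\alpha_2$ is joined to $\alpha_4$. Let $\Phi$ be the set of $63$ positive roots, and let $U\subset\ft$ be the locus where no root vanishes. Put $\rho=(1,\dots,1)$, so that $1\leq\alpha(\rho)\leq17$ for $\alpha\in\Phi$. For a vector $\delta$ in a symplectic module, write $n_\delta(x)=\langle x,\delta\rangle\delta$.

\begin{proposition}\label{prop:family}
There are generators $p_i$ of $\Q[\ft]^W$ such that the projective curves
\[
C_t:\quad y^3=x^3y+p_{10}x^2+x(p_2y^2+p_8y+p_{14})+p_6y^2+p_{12}y+p_{18}
\]
have the following properties.
\begin{enumerate}
\item $C_t$ is smooth for $t\in U$, and $U\to\mathcal M_3$ is dominant.
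\item The $2$-torsion of the relative Jacobian is a constant group scheme over $U$.
\item The standard generators $\sigma_i$ of the Artin group $\pi_1(U(\C)/W)$ act on $H_1(C_t(\C),\Z)$ by $1+n_{\delta_i}$. The vanishing cycles $\delta_i$ span this lattice, and $\langle\delta_i,\delta_k\rangle$ is $\pm1$ if $\alpha_i,\alpha_k$ are adjacent and $0$ otherwise.
\end{enumerate}
\end{proposition}
\begin{proof}
These facts are known. The affine curves form the semi-universal deformation of the $E_7$ singularity. For the equation, smoothness and (2), see \cite[Theorem 3.8, Corollaries 3.16 and 4.12]{Tho}. Every smooth complex quartic with an ordinary flex occurs \cite{Loo}. Part (3) is the Picard--Lefschetz description of the monodromy of a simple singularity \cite{AGV}.
\end{proof}

The map $\alpha_i\mapsto\delta_i$ induces a surjection from the root lattice modulo $2$ onto $J[2]$. It respects the pairings and the actions of $W$, and its kernel is spanned by $\alpha_2+\alpha_5+\alpha_7$. It identifies $\Phi$ with $J[2]\setminus\{0\}$. A loop in $U$ around $\alpha=0$ is conjugate in the Artin group to some $\sigma_i^2$, so it acts by $1+2n_\delta$ with $\delta\equiv\alpha$ modulo $2$.

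\begin{lemma}\label{lem:Sigma}
For every sufficiently large finite set of places $\Sigma$ the following hold.
\begin{enumerate}
\item Let $v\notin\Sigma$ and $t\in\ft(\Z_v)$. Suppose that $\beta_1,\dots,\beta_k\in\Phi$ are linearly independent, that each $\beta_i(t)$ has valuation one, and that all other $\alpha(t)$ are units. Then a generator of the pro-$2$ inertia group acts on $T$ by $\prod_i(1+2n_{\epsilon_i})$, where the $\epsilon_i\in T$ are pairwise orthogonal and $\epsilon_i\equiv\beta_i$.
\item Let $t\in U(\Q)$, and suppose the $\alpha(t)$ are linearly independent in $(\Q^\times\otimes\F_2)/H_\Sigma$. Then $J_t$ has open $2$-adic Galois image, $\kappa(C_t)\neq0$, and $J_t(\Q)$ is infinite.
\end{enumerate}
\end{lemma}
\begin{proof}
Outside a finite set of primes, the family extends smoothly over the complement of the root hyperplanes in $\ft_\Z$. In (1) these hyperplanes have relative normal crossings at the reduction of $t$. By Abhyankar's lemma, inertia acts through the product of the commuting local monodromies around the $\beta_i=0$. Two transvections commute only if their vectors are orthogonal. This proves (1).

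For (2), dominance implies that the image of $\pi_1(U(\C))$ has finite index in the mapping class group. Hence $\pi_1(U)$ has open image in $\GSp(T)$. The curves have two sections $P,Q$ at infinity. The Ceresa cycle based at $P$ gives a class in $H^1(U,\wedge^3T(-1))$. On the Torelli group its primitive part is a nonzero multiple of the Johnson homomorphism \cite{HM}, so that part is not torsion.

A torsion section over $U_\C$ is fixed by all the $1+2n_{\delta_i}$, so is killed by $2$. Since a quartic is not hyperelliptic, $P-Q$ has infinite order. By the Lang--N\'eron theorem its Kummer class in $H^1(U,T)$ is not torsion.

Cocycles for these two classes define a homomorphism
\[
\pi_1(U)\to(T\oplus\wedge^3T(-1))\rtimes\GSp(T).
\]
Its image $\Pi$ is a finitely generated pro-$2$ group. For large $\Sigma$, the finite subgroup $\Hom(\Pi,\F_2)$ of $H^1(U,\F_2)=\mathcal O(U)^\times\otimes\F_2$ lies in the span of $H_\Sigma$ and the roots. Evaluation at $t$ is injective on this span. So the Galois group at $t$ surjects onto the Frattini quotient of $\Pi$, and hence onto $\Pi$. Since inflation is injective on $H^1$, both classes remain non-torsion at $t$.
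\end{proof}

Fix such a set $\Sigma$, containing $\infty$ and all primes up to $63$. For $v\notin\Sigma$, we call $t$ as in (1) \emph{good} if $k=0$, and \emph{nodal of type} $\beta_1$ if $k=1$.

\section{Boundary maps at nodal primes}
For $\delta\in T$, the derivation of $\wedge^3T$ induced by $n_\delta$ preserves $\Lambda_1$ and $\Lambda_2$. We denote it by $\widetilde N_\delta$, and put $\widetilde N_\delta=n_\delta$ on $\Lambda_0$. Since $n_\delta$ has rank one, $1+2n_\delta$ acts on each $\Lambda_j$ by $1+2\widetilde N_\delta$. The induced operator on $M_j$ depends only on $\alpha=\delta\bmod2$. We call it $N_\alpha$, and write $I_\alpha$ for its image.

Let $\chi$ be the cyclotomic character. The map $g\mapsto(g-\chi(g))/2$ is a homomorphism $\pi_1(U)\to\End(M)$ which factors through $\Pi$. Evaluating it on loops around the hyperplanes shows that its class is
\[
c=c_0+\sum_{\alpha\in\Phi}\alpha\otimes N_\alpha,\qquad c_0\in H_\Sigma\otimes\End(M).
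\]
We will not need to know $c_0$. As $\iota$ is equivariant, $c$ is the same for $j=0$ and $j=1$.

\begin{proposition}\label{prop:nodal}
If $t$ is nodal of type $\alpha$ at $v$, then
\[
\cL_v(t)=\{x\in\Q_v^\times\otimes M:\ \val_v(x)\in I_\alpha,\ (c(t),x)_v=0\},
\]
and $\val_v(\cL_v(t))=I_\alpha$. In particular $\cL_v^{(0)}(t)=\cL_v^{(1)}(t)$.
\end{proposition}
\begin{proof}
The maximal pro-$2$ quotient of the Galois group of $\Q_v$ is generated by an inertia element $\tau$ and a Frobenius $\phi$, with the single relation $\phi\tau\phi^{-1}=\tau^v$. A cocycle in $\Lambda$ is given by its values $a$ at $\tau$ and $b$ at $\phi$, subject to
\begin{equation}\label{eq:tame}
\big(\phi-(1+\tau+\dots+\tau^{v-1})\big)a=(\tau^v-1)b.
\end{equation}
Here $\tau$ acts by $1+2\widetilde N_\delta$. Using \eqref{eq:split} with $\delta\in T_1$, we see that $\widetilde N_\delta$ has square zero and saturated image. Every cohomology class is torsion, so $a\in\widetilde N_\delta\Lambda$. Then \eqref{eq:tame} reads $(\phi-v)a=2v\widetilde N_\delta b$. Dividing by $2$ and passing to $M$ gives
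\[
a\in I_\alpha,\qquad c(\phi)a=N_\alpha b.
\]
Let $\pi$ be a uniformiser whose square root is fixed by $\phi$. Then $x=\pi\otimes a+u\otimes b$ and $c(t)=\pi\otimes N_\alpha+u\otimes c(\phi)$, so these are the conditions in the statement.

Their solution space has dimension at most $\dim I_\alpha+\dim\Ker N_\alpha=\dim M$, with equality only if every $a\in I_\alpha$ occurs. Since $\cL_v$ is Lagrangian it has dimension $\dim M$, and the proposition follows.
\end{proof}

\subsection{The algebra of monodromy operators}
If $\alpha\in P_1$, then $N_\alpha$ acts as $n_\alpha\oplus0\oplus0$ on $M_1=P_1\oplus P_2\oplus P_3$, and as $n_\alpha\otimes1\otimes1$ on $M_2$. Any nondegenerate plane in $J[2]$ can be taken as $P_1$. So $N_\alpha$ is self-adjoint of square zero, and has rank $1$ on $M_1$ and rank $4$ on $M_2$.

\begin{lemma}\label{lem:algebra}
\begin{enumerate}
\item $\sum_{\alpha\in\Phi}N_\alpha=0$.
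\item If $\langle\alpha,\beta\rangle=1$, then $N_\alpha N_\beta N_\alpha=N_\alpha$ and $(N_\beta+N_{\alpha+\beta})N_\alpha=N_\alpha$. On $M_2$ we also have $\Ker N_\alpha\cap\Ker N_\beta=0$.
\item $\langle m,N_\alpha m\rangle=0$ for all $m\in M_2$.
\item The products $N_{\beta_k}N_{\gamma_k}\cdots N_{\beta_1}N_{\gamma_1}$, with $k\geq1$ and $\langle\beta_i,\gamma_i\rangle=1$ for all $i$, span $\End(M_1)\times\End(M_2)$. In particular $\sum I_\alpha=M$ and $\bigcap\Ker N_\alpha=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The matrix entries of $N_\alpha$ are quadratic polynomials in $\alpha\in\F_2^6$, so they sum to zero. Part (2) is checked in $\End(P_1)$, with $P_1$ spanned by $\alpha$ and $\beta$. Part (3) holds because the tensor product of a symmetric form and an alternating form is alternating.

The span in (4) is closed under multiplication, and contains every $N_\alpha$ by (2). It surjects onto $\End(M_1)$: the operator $n_\beta n_\gamma$ is $x\mapsto\langle x,\gamma\rangle\beta$, and for fixed $\gamma$ the permitted $\beta$ span $J[2]$. Hence it surjects onto $\End(M_2)=\bigotimes\End(P_i)$ as well, by the same argument in each $P_i$. For nonzero $\alpha\in P_1$ and $\beta\in P_2$, the operator $N_\alpha N_\beta$ vanishes on $M_1$ but not on $M_2$. As $\End(M_2)$ is simple, (4) follows.
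\end{proof}

\subsection{Cocycles on the root system}
By a \emph{flat} we mean the set of positive roots in a two-dimensional subspace spanned by roots. A flat is either an orthogonal pair or a triple $\{\alpha,\beta,\alpha+\beta\}$. Let $Z(M)$ be the space of tuples $(a_\alpha)\in\bigoplus_\Phi I_\alpha$ such that
\begin{equation}\label{eq:cocycle}
\sum_{\beta\in X\setminus\{\alpha\}}(N_\alpha a_\beta+N_\beta a_\alpha)=0
\end{equation}
for every flat $X$ and every $\alpha\in X$. Put $d_1=7$ and $d_2=8$.

\begin{lemma}\label{lem:Z}
We have $\dim Z(M_j)\leq d_j$ for $j=1,2$.
\end{lemma}
\begin{proof}
If $\alpha=\beta+\gamma$ is a sum of two positive roots, then \eqref{eq:cocycle} and Lemma \ref{lem:algebra}(2) give $a_\alpha=N_\alpha(a_\beta+a_\gamma)$. By induction on height, the tuple is determined by its entries $a_1,\dots,a_7$ at the simple roots. This settles the case $j=1$.

For $j=2$ it is enough to show that the tuple vanishes if $a_6=a_7=0$. For orthogonal roots, \eqref{eq:cocycle} says that $N_\alpha a_\beta=N_\beta a_\alpha$. So $a_1,\dots,a_4$ are killed by $N_{\alpha_6}$ and $N_{\alpha_7}$, and are zero by Lemma \ref{lem:algebra}(2). Then $a_5$ is killed by $N_{\alpha_1}$ and $N_{\alpha_3}$, and is also zero.
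\end{proof}

\section{Selmer conditions at the remaining places}

\subsection{Continuity}
\begin{lemma}\label{lem:cont}
In a family of principally polarised abelian threefolds with constant $2$-torsion over a smooth $\Q_v$-variety $B$, the map $t\mapsto\cL_v(t)$ is locally constant on $B(\Q_v)$.
\end{lemma}
\begin{proof}
At $\infty$ the Galois module $T$ is itself locally constant. Let $v$ be finite, and suppose $t_n\to t$. Passing to a subsequence, we may assume that $\cL_v(t_n)=\cL'$ is constant. By Lemma \ref{lem:local}(2) it is enough to show that $\cL'\subset\cL_v(t)$.

Finite \'etale covers are locally constant on $\Q_v$-points. So for each $m$ and all large $n$ there are symplectic Galois isomorphisms $J_{t_n}[2^m]\simeq J_t[2^m]$ which are the identity on $2$-torsion. They can be chosen compatibly with lowering $m$. Lift $x\in\cL'$ to $x_n\in H^1_f(\Q_v,\Lambda_{t_n})$. The groups $H^1(\Q_v,\Lambda_t/2^m)$ are finite, so a subsequence of the $x_n$ converges to a lift $x_\infty\in H^1(\Q_v,\Lambda_t)$ of $x$. If $v$ is odd we are done.

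Let $v=2$. For large $n$ the $3$-torsion of $J_{t_n}$ is rational over $K=\Q_2(J_t[3])$, so $J_{t_n}$ is semistable over $K$. The extension of $\Z_2$ by $\Lambda_{t_n}$ defined by $x_n$ is then semistable over $K$, with Hodge--Tate weights in a fixed interval. Liu's theorem \cite{Liu} says that a Galois lattice is semistable if each of its reductions modulo $2^m$ is a quotient of a semistable lattice with weights in a fixed interval. Hence $x_\infty$ lies in $H^1_g$, which equals $H^1_f$.
\end{proof}

\begin{lemma}\label{lem:product}
For each place $v$ there is $t\in U(\Q_v)$, integral if $v$ is finite, with $\cL_v^{(0)}(t)=\cL_v^{(1)}(t)$.
\end{lemma}
\begin{proof}
Let $t_0$ have coordinates $0$ at $\alpha_1,\alpha_3,\alpha_6,\alpha_7$ and $1$ elsewhere. The roots vanishing at $t_0$ form a system $A_2\times A_2$. Let $T_1$ be spanned by $\delta_1,\delta_3$, let $T_2$ be spanned by $\delta_6,\delta_7$, and let $T_3$ be their orthogonal complement.

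The monodromy of the line $t_0+s\rho$ around $s=0$ is $(\sigma_1\sigma_3)^3(\sigma_6\sigma_7)^3$. It acts by $-1$ on $T_1\oplus T_2$ and by $1$ on $T_3$. So over the curve $t_0+s^2\rho$ the Jacobian extends to an abelian scheme at $s=0$. Let $A/\Q$ be the fibre there.

The Galois action on $T_2A$ factors through the fundamental group of the part of $U$ in the henselisation of $\ft$ at $t_0$. This group permutes the inertia groups above each root hyperplane. As $\gamma$ runs over the inertia elements belonging to the first $A_2$, the modules $(\gamma-1)T$ span $2T_1$. Hence $T_1$ is Galois stable, and similarly so are $T_2$ and $T_3$.

For $A$ the decomposition \eqref{eq:split} is therefore equivariant, and $\Lambda_1\to M_1$ is the reduction of the projection to $T$. Thus $\cL^{(0)}_v=\cL^{(1)}_v$ for $A$. By Lemma \ref{lem:cont} the same holds for small $s\neq0$.
\end{proof}

\subsection{Parity}
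For $t\in U(\Q)$, let $e(t)$ be the dimension of the space of classes in $H_\Sigma\otimes M_2$ which lie in $\cL_v^{(2)}(t)$ for all $v\in\Sigma$. It depends only on the local conditions at $\Sigma$.

\begin{proposition}\label{prop:parity}
We have
\[
\dim\Sel^{(2)}(t)\equiv e(t)+\sum_{v\notin\Sigma}\dim\val_v(\cL_v^{(2)}(t))\pmod 2.
\]
\end{proposition}
\begin{proof}
We follow the method of \cite{PR} and \cite{KMR}, for which we need a theta group. Give $\widetilde\cH=\Lambda_2\times\Z_2(1)$ the product
\[
(x,s)(y,s')=(x+y,s+s'+\langle x,y\rangle).
\]
Modulo $4$, the pairing induces an alternating form on $\Lambda_2'/2\Lambda_2$ with values in $2\Z_2(1)/4\Z_2(1)=\F_2$. Choose a quadratic form $\omega$ with this polarisation. The pairs $(x,s)$ with $x\in\Lambda_2'$ and $s\equiv\omega(x)\bmod4$ form a subgroup. It is normal because $\langle\Lambda_2',\Lambda_2\rangle\subset2\Z_2(1)$, and it is Galois stable because Galois acts trivially on $\Lambda_2/2\Lambda_2$. The quotient is a central extension
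\[
1\to\mu_4\to\cH\to M_2\to1
\]
whose commutator is the pairing on $M_2$.

By \cite[Proposition 2.9]{PR}, the connecting map $Q_v:H^1(\Q_v,M_2)\to H^2(\Q_v,\mu_4)$ satisfies $Q_v(x+y)-Q_v(x)-Q_v(y)=\langle x,y\rangle_v$. Taking $x=y$ shows that $Q_v$ is an $\F_2$-valued quadratic form. It vanishes on $\cL_v^{(2)}$. Indeed the connecting map of $\widetilde\cH$ is $x\mapsto x\cup x$, the group $H^2(\Q_v,\Z_2(1))$ is torsion-free, and $H^1_f(\Q_v,\Vp)$ is isotropic.

Next let $g$ be an inertia element at $v\notin\Sigma$, and write $gx=x+2y$. Then $g(x,s)=(x,s)(2y,-2\langle x,y\rangle)$. In $M_2$ we have $y=c(g)x$, and $c(g)$ is a sum of operators $N_\alpha$. So $\langle x,y\rangle$ is even by Lemma \ref{lem:algebra}(3). Thus $\cH$ is unramified at $v$, and $Q_v$ vanishes on unramified classes.

Take $S\supset\Sigma$ containing the bad primes of $J_t$, and give $\bigoplus_{v\in S}H^1(\Q_v,M_2)$ the form $\sum Q_v$. It has the following three isotropic subspaces of half its dimension. The first is $H_S\otimes M_2$, by reciprocity. The second is $\bigoplus\cL_v^{(2)}$. The third is obtained from the second by using the unramified conditions outside $\Sigma$. For three such subspaces $A,B,B'$ of a quadratic space, one has
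\[
\dim(A\cap B)-\dim(A\cap B')\equiv\dim B/(B\cap B')\pmod2
\]
\cite[\S2]{KMR}. This is the assertion.
\end{proof}

Good and nodal primes contribute $0$ and $4$ to the sum. We now find a prime with an odd contribution.

\begin{lemma}\label{lem:triple}
There are a prime $\ell\notin\Sigma$ and an integral point $t\in U(\Q_\ell)$ such that $\dim\val_\ell(\cL_\ell^{(2)}(t))=5$ and $\cL_\ell^{(0)}(t)=\cL_\ell^{(1)}(t)$.
\end{lemma}
\begin{proof}
Let $t_0$ have coordinates $0$ at $\alpha_1,\alpha_4,\alpha_6$ and $1$ elsewhere, and take $t=t_0+\ell\rho$. By Lemma \ref{lem:Sigma}, $\tau$ acts by $\prod_{i=1}^3(1+2n_{\epsilon_i})$. The $\epsilon_i$ are orthogonal and are independent modulo $2$, so we may choose \eqref{eq:split} with $\epsilon_i\in T_i$.

Let $\Lambda^\circ$ be the saturation of $(\tau-1)\Lambda$, and let $I$ be its image in $M$. For $j=0,1$ the space $I$ is spanned by $\alpha_1,\alpha_4,\alpha_6$. For $j=2$ it has dimension $5$, because $\tau$ has Jordan blocks of sizes $4,2,2$ on $T_1\otimes T_2\otimes T_3\otimes\Q_2$. Choose $m\geq2$, independently of $\ell$ and $j$, such that $2^m\Lambda^\circ\subset2(\tau-1)\Lambda$.

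On the curve $t_0+s^{2^m}\rho$, the scheme $J[2^m]$ extends to a finite \'etale scheme over $s=0$. This spreads out over $\Z[1/N]$ for some $N$. Choose $\ell\nmid N$ outside $\Sigma$ which splits completely in the fibre at $s=0$. Then $\ell\equiv1\bmod2^m$, and by Hensel's lemma $J_t[2^m]$ is rational over $\Q_\ell(\ell^{1/2^m})$. Take the Frobenius $\phi$ to fix this totally ramified field.

In any cocycle we have $a\in\Lambda^\circ$, since its class is torsion. Conversely, if $a\in\Lambda^\circ$ then the left side of \eqref{eq:tame} lies in $2^m\Lambda^\circ$. As $(\tau^\ell-1)\Lambda=(\tau-1)\Lambda$, there is a solution with $b\in2\Lambda$. So $\val_\ell(\cL_\ell)=I$ and $\ell\otimes I\subset\cL_\ell$. Being Lagrangian, $\cL_\ell$ equals $(\ell\otimes I)\oplus(u\otimes I^\perp)$.
\end{proof}

\section{Descent in a pencil}
We now combine these local results to prove the following.

\begin{proposition}\label{prop:main}
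There is a Zariski dense set of $t\in U(\Q)$ which satisfy the hypothesis of Lemma \ref{lem:Sigma}(2), and for which
\[
\Sel^{(0)}(t)=\Sel^{(1)}(t),\qquad\dim\Sel^{(1)}(t)\leq7,\qquad\dim\Sel^{(2)}(t)\leq8.
\]
\end{proposition}

\subsection{Plan of the proof of Proposition \ref{prop:main}}
We restrict to a plane in $\ft$, and take points at which every root is a prime times a prescribed $S$-unit. We first arrange that the Selmer groups depend only on the local data at $S$, and that the classes which involve no auxiliary prime inject into $Z(M)$. We then remove the other classes two at a time.

\subsection{Choosing the pencil}
Given $t',t''\in\ft(\Z)$, we identify $z=(z_1,z_2)$ with $z_1t'+z_2t''$. The root $\alpha$ vanishes at $z_\alpha=(\alpha(t''),-\alpha(t'))$. For $\beta\neq\alpha$ put $R_{\alpha\beta}=\beta(z_\alpha)$. Up to sign this integer depends only on the flat $X$ containing $\alpha$ and $\beta$, and we also call it $R_X$.

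\begin{lemma}\label{lem:pencil}
Let $Y\subset\ft$ be a hypersurface. We can choose $t'\in U\setminus Y$ and $t''$ so that:
\begin{enumerate}
\item $\cL_v^{(0)}(t')=\cL_v^{(1)}(t')$ for $v\in\Sigma\cup\{\ell\}$, and $\dim\val_\ell(\cL_\ell^{(2)}(t'))=5$;
\item for each flat $X$ there is a prime $w_X\notin\Sigma\cup\{\ell\}$ which divides $R_X$ exactly once, and divides no other $R_{X'}$;
\item for each $\alpha$, no prime outside $\Sigma$ divides both $\alpha(t')$ and $\alpha(t'')$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a flat $X$, take an integral $t_0'$ at which exactly the roots in $X$ vanish. For a general integral $t_0''$ we have $R_X=0$ and $R_{X'}\neq0$ for $X'\neq X$. If $t_1$ is a general integral point and $w_X$ is a large prime, then the pair $(t_0'+w_Xt_1,t_0'')$ satisfies (2) for $X$. So (2) follows from congruences modulo the squares of distinct primes $w_X$.

By Lemmas \ref{lem:cont}, \ref{lem:product} and \ref{lem:triple}, condition (1) follows from congruences on $t'$ and the choice of a Weyl chamber. Choose $t'\in U\setminus Y$ satisfying all of these. Then choose $t''$ satisfying the congruences at the $w_X$, and congruent to $\rho$ modulo every other prime outside $\Sigma$ which divides some $\alpha(t')$. Condition (3) holds at $w_X$ too, because each root lies in a flat other than $X$.
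\end{proof}

Let $S_0$ consist of $\Sigma$, $\ell$ and the primes dividing some $R_X$. By (3), there is a good point in $\Z_v^2$ for every $v\notin\Sigma$, since $63$ lines cannot cover $\F_v^2$. For a prime $q\notin S_0$, a \emph{standard point of type} $\alpha$ is a point $z_q\in\Z_q^2$ with $z_q\equiv z_\alpha\bmod q$ and $\alpha(z_q)=q$. It is nodal of type $\alpha$.

\subsection{Selmer groups in terms of local data}
A \emph{datum} $D$ is a finite set of places $S\supset S_0$, together with points $z_v\in\Z_v^2$ (or $\R^2$) for $v\in S$ at which no root vanishes. An \emph{extension} of $D$ is obtained by adding places. A \emph{realisation} of $D$ is a point $z\in\Z^2$ such that:
\begin{itemize}
\item for $v\in S$, each $\alpha(z)/\alpha(z_v)$ is a square in $\Q_v^\times$, and $\cL_v^{(j)}(z)=\cL_v^{(j)}(z_v)$ for all $j$;
\item each $\alpha(z)$ is an $S$-unit times a prime $p_\alpha\notin S$, and the $p_\alpha$ are distinct.
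\end{itemize}
A realisation is nodal of type $\alpha$ at $p_\alpha$, and good at all other primes outside $S$. It satisfies the hypothesis of Lemma \ref{lem:Sigma}(2).

\begin{lemma}\label{lem:GT}
The realisations of a datum are Zariski dense in the plane.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:cont}, the first condition holds if $z$ lies in a suitable class $z_0+N\Z^2$, with $N$ an $S$-unit, and each $\alpha(z)$ has the sign of $\alpha(z_\infty)$. Let $s_\alpha$ be the $S$-unit with the sign and valuations of the $\alpha(z_v)$. For $N$ sufficiently divisible, $f_\alpha(n)=\alpha(z_0+Nn)/s_\alpha$ has integer coefficients and takes values prime to $S$.

The linear parts of the $f_\alpha$ are pairwise non-proportional, and are all positive on some open cone. For each prime, some $n$ makes all the $f_\alpha(n)$ prime to it. Under these hypotheses the theorem of Green, Tao and Ziegler \cite{GT1,GT2,GTZ} gives $\gg B^2/(\log B)^{63}$ points $n$ of size at most $B$ at which all the $f_\alpha(n)$ are prime. Only $O(B)$ of these lie on any given curve, for instance on $f_\alpha=f_\beta$.
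\end{proof}

From now on $M$ is $M_1$ or $M_2$. Let $H_D$ be the subspace of $\mathcal O(U)^\times\otimes\F_2$ spanned by $H_S$ and the roots, and let $H^\flat\subset H_D$ be spanned by $H_{S_0}$ and the roots. We write elements of $H_D\otimes M$ as
\[
x=x_0+\sum_\alpha\alpha\otimes a_\alpha(x),\qquad x_0\in H_S\otimes M.
\]
Call $x$ \emph{admissible} if $a_\alpha(x)\in I_\alpha$ for all $\alpha$ and $\sum a_\alpha(x)=0$. For such $x$ define
\begin{gather*}
x^\alpha=x_0+\sum_{\beta\neq\alpha}R_{\alpha\beta}\otimes a_\beta(x),\qquad
c^\alpha=c_0+\sum_{\beta\neq\alpha}R_{\alpha\beta}\otimes N_\beta,\\
\res_\alpha(x)=N_\alpha x^\alpha+c^\alpha a_\alpha(x)\in H_S\otimes M.
\end{gather*}
Let $\cS^+(D)$ be the space of pairs $(x,b)$, with $x$ admissible and $b\in M$, such that $x(z_v)\in\cL_v(z_v)$ for all $v\in S$ and
\begin{equation}\label{eq:big}
\sum_{v\in S}(\res_\alpha(x),\alpha(z_v))_v=N_\alpha b\qquad\text{for all }\alpha\in\Phi.
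\end{equation}
Put $\cS(D)=\{x:(x,0)\in\cS^+(D)\}$. We add a subscript $j$ to specify $M=M_j$. Call $D$ \emph{rigid} if the projection $\cS_j^+(D)\to M_j$ is onto for $j=1,2$.

\begin{lemma}\label{lem:realise}
Let $z$ be a realisation of $D$.
\begin{enumerate}
\item For admissible $x$, equation \eqref{eq:big} holds for $\alpha$ if and only if $x(z)+u\otimes b\in\cL_{p_\alpha}(z)$.
\item If $D$ is rigid, then $x\mapsto x(z)$ is an isomorphism $\cS_j(D)\simeq\Sel^{(j)}(z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p=p_\alpha$. Then $z\equiv\lambda z_\alpha\bmod p$ for a unit $\lambda$, and $\pi=\lambda\alpha(z)$ is a uniformiser. Since $\sum a_\beta(x)=0$ and $\sum N_\beta=0$, over $\Q_p$ we have
\[
x(z)=x^\alpha+\pi\otimes a_\alpha(x),\qquad c(z)=c^\alpha+\pi\otimes N_\alpha.
\]
Hence $(c(z),x(z))_p=(\res_\alpha(x),\alpha(z))_p$. By Hilbert reciprocity this is the left side of \eqref{eq:big}. As $(c(z),u\otimes b)_p=N_\alpha b$, part (1) follows from Proposition \ref{prop:nodal}.

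A Selmer class is unramified outside $S$ and the $p_\alpha$, so it equals $y(z)$ for a unique $y\in H_D\otimes M$. The condition at $p_\alpha$ gives $a_\alpha(y)\in I_\alpha$. For $(x,b)\in\cS^+(D)$, part (1) and reciprocity give
\[
0=\sum_v\langle x(z),y(z)\rangle_v=\sum_\alpha\langle b,a_\alpha(y)\rangle.
\]
By rigidity $\sum a_\alpha(y)=0$. So $y$ is admissible, and (2) follows from (1).
\end{proof}

\begin{lemma}\label{lem:prepare}
Let $D_0$ be a datum which is good at each $w_X$. By adding nodal points we can extend it to a rigid datum $D_1$ such that every extension $D$ of $D_1$ satisfies
\[
\dim\big(\cS_j(D)\cap(H^\flat\otimes M_j)\big)\leq d_j\qquad(j=1,2).
\]
\end{lemma}
\begin{proof}
For each $\alpha\in\Phi$ and each $\psi\in\Hom(H_{S_0},\F_2)$, add a new prime $q$ whose Legendre symbol on $H_{S_0}$ is $\psi$, with a standard point of type $\alpha$. For admissible $x\in H^\flat\otimes M$ we have $(c(z_q),x(z_q))_q=\psi(\res_\alpha(x))$. So if $x$ satisfies the local conditions at all these primes, then $\res_\alpha(x)=0$ for all $\alpha$.

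Suppose $x$ also satisfies the local conditions at the $w_X$. Then $\val_{w_X}(x_0)=0$, and $\val_{w_X}(c_0)=0$ as $w_X\notin\Sigma$. For $\alpha\in X$, the equation $\val_{w_X}(\res_\alpha(x))=0$ is therefore \eqref{eq:cocycle}. Thus $(a_\alpha(x))\in Z(M)$. If this tuple is zero then $N_\alpha x_0=0$ for all $\alpha$, so $x=0$. The bound now follows from Lemma \ref{lem:Z}.

It remains to achieve rigidity. For each $\alpha$ in turn, add a prime $r$ modulo which all the current $S$-units are squares. Take $z_r$ to be $u$ times a standard point of type $\alpha$. By quadratic reciprocity, $r$ is a square at every other place of the resulting datum $D_1$. Let $a\in I_\alpha$ and $x=r\otimes a$. By Lemma \ref{lem:algebra}(1) we have $c(z_r)=r\otimes N_\alpha$, so $x$ satisfies all the local conditions of $D_1$. For every root $\beta$ we have $\res_\beta(x)=r\otimes N_\beta a$ and $(r,\beta(z_r))_r=1$. Hence $(x,a)\in\cS^+(D_1)$. The $I_\alpha$ span $M$, so $D_1$ is rigid.
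\end{proof}

\subsection{Chains of auxiliary primes}
Let $D$ be a datum. Let $\mathcal Q$ be a finite set of primes outside $S$, modulo each of which every $S_0$-unit is a square. Extend $D$ to $D'$ by a standard point of some type $\alpha_q$ at each $q\in\mathcal Q$. We call $D'$ a \emph{clean} extension of $D$.

Let $\psi_q\in(H_D/H^\flat)^*$ be the functional given on $H_S$ by the Legendre symbol modulo $q$. Let $e_{qq'}=e_{q'q}\in\F_2$ be the Legendre symbols between distinct primes of $\mathcal Q$, and put $e_{qq}=0$. Choosing the primes one at a time by Dirichlet's theorem, we can prescribe the $\alpha_q$, the $\psi_q$ and the graph $(e_{qq'})$ arbitrarily.

Write an admissible element of $H_{D'}\otimes M$ as $x'=x+\sum q\otimes m_q$, with $x\in H_D\otimes M$. Then $c(z_q)=q\otimes N_{\alpha_q}$ and
\[
x'(z_q)=q\otimes(m_q+a_{\alpha_q}(x))+u\otimes\Big(\psi_q(x)+\sum_{q'}e_{qq'}m_{q'}\Big).
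\]
So the local conditions at $\mathcal Q$ are
\begin{equation}\label{eq:Q}
m_q\in I_{\alpha_q},\qquad N_{\alpha_q}\Big(\psi_q(x)+\sum_{q'}e_{qq'}m_{q'}\Big)=0\qquad(q\in\mathcal Q).
\end{equation}
Define a linear functional on $H_D\otimes M$ by
\[
F_{x'}(y)=\sum_q\langle m_q,\psi_q(y)\rangle.
\]

\begin{lemma}\label{lem:clean}
Suppose $x'$ is admissible and satisfies \eqref{eq:Q}.
\begin{enumerate}
\item If $F_{x'}=0$, then $(x',b)\in\cS^+(D')$ if and only if $(x,b)\in\cS^+(D)$.
\item If $(x',b)\in\cS^+(D')$, then $F_{x'}$ vanishes on $\cS(D)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The prime $q$ is a square at the places of $S_0$, and has class $u^{\psi_q(v)}$ at $v\in S\setminus S_0$. So if $F_{x'}=0$ then $\sum q\otimes m_q$ is trivial at every $v\in S$. It remains to see that the terms of \eqref{eq:big} at $q\in\mathcal Q$ vanish. If $\alpha\neq\alpha_q$ then $\alpha(z_q)$ is a square. If $\alpha=\alpha_q$ then the term is $(\res_\alpha(x'),q)_q$, which is the second expression in \eqref{eq:Q}. This proves (1).

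For (2), let $z$ be a realisation of $D'$ and let $y\in\cS(D)$. We compute the local pairings of $x'(z)$ with $y(z)$. They vanish at $S$ and at the good primes. At $q\in\mathcal Q$ we have $y(z)+u\otimes\psi_q(y)\in\cL_q$, so the pairing is
\[
\langle m_q+a_{\alpha_q}(x),\psi_q(y)\rangle.
\]
Put $s_\alpha=\sum_{\alpha_q=\alpha}\psi_q(y)$. The left side of \eqref{eq:big} for $y$ and the datum $D'$ is $N_\alpha s_\alpha$. By Lemma \ref{lem:realise}(1), both $y(z)+u\otimes s_\alpha$ and $x'(z)+u\otimes b$ lie in $\cL_{p_\alpha}$. So the pairing at $p_\alpha$ is
\[
\langle a_\alpha(x),s_\alpha\rangle+\langle b,a_\alpha(y)\rangle.
\]
Now add over all places. The terms involving $a_\alpha(x)$ cancel, and $\sum a_\alpha(y)=0$. The total is $F_{x'}(y)$, which is zero by reciprocity.
\end{proof}

\begin{lemma}\label{lem:kill}
Let $D$ be a rigid datum.
\begin{enumerate}
\item There is a rigid clean extension which increases $\dim\cS_1$ by $1$ and $\dim\cS_2$ by $4$.
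\item Let $j\in\{1,2\}$, and suppose the image of $\cS_j(D)$ in $(H_D/H^\flat)\otimes M_j$ has dimension at least two. Then there is a rigid clean extension which decreases $\dim\cS_j$ by $2$ and leaves $\dim\cS_{3-j}$ unchanged.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), add one prime $q$ with $\psi_q=0$. By Lemma \ref{lem:clean}(1), $\cS^+(D')=\cS^+(D)\oplus(q\otimes I_{\alpha_q})$, with $b=0$ on the second summand.

For (2), first let the graph be a path $q_1,\dots,q_{2k}$, with types $\gamma_1,\beta_1,\dots,\gamma_k,\beta_k$ satisfying $\langle\beta_i,\gamma_i\rangle=1$. Take $\psi_{q_1}=\psi$ and $\psi_{q_{2k}}=\psi'$, and let the other $\psi_q$ be zero. Write $m_i=m_{q_i}$, and put $m_0=\psi(x)$ and $m_{2k+1}=\psi'(x)$. Then \eqref{eq:Q} says that $m_{2i-1}\in I_{\gamma_i}$, $m_{2i}\in I_{\beta_i}$, and
\[
N_{\gamma_i}(m_{2i-2}+m_{2i})=0,\qquad N_{\beta_i}(m_{2i-1}+m_{2i+1})=0.
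\]
By Lemma \ref{lem:algebra}(2), these conditions are equivalent to
\[
m_{2i}=N_{\beta_i}N_{\gamma_i}m_{2i-2},\qquad m_{2i-1}=N_{\gamma_i}N_{\beta_i}m_{2i+1}.
\]
So there is exactly one solution for each admissible $x$. Put $E=N_{\beta_k}N_{\gamma_k}\cdots N_{\beta_1}N_{\gamma_1}$. Since the $N_\alpha$ are self-adjoint, the solution has
\begin{equation}\label{eq:E}
F_{x'}(y)=\langle E\psi(x),\psi'(y)\rangle+\langle E\psi(y),\psi'(x)\rangle.
\end{equation}
For a disjoint union of paths the solution is again unique, and the expressions \eqref{eq:E} add. By Lemma \ref{lem:algebra}(4), we can therefore obtain any finite sum of expressions \eqref{eq:E}, with arbitrary $\psi,\psi'$ and arbitrary $E\in\End(M_1)\times\End(M_2)$.

Choose functionals $\xi,\eta$ on $(H_D/H^\flat)\otimes M_j$ which are independent on $\cS_j(D)$. Write
\[
\xi(x)=\sum_i\langle f_i,\psi_i(x)\rangle,\qquad\eta(x)=\sum_h\langle g_h,\psi_h'(x)\rangle.
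\]
For each pair $(i,h)$ use $\psi_i$, $\psi_h'$ and the operator $E$ which is $m\mapsto\langle f_i,m\rangle g_h$ on $M_j$ and zero on $M_{3-j}$. This gives a clean extension $D'$ with
\[
F_{x'}=\xi(x)\eta+\eta(x)\xi\quad\text{for }M_j,\qquad F_{x'}=0\quad\text{for }M_{3-j}.
\]
The first functional vanishes on $\cS_j(D)$ only if $\xi(x)=\eta(x)=0$. So Lemma \ref{lem:clean} gives
\[
\cS_j^+(D')\simeq\{(x,b)\in\cS_j^+(D):\xi(x)=\eta(x)=0\},\qquad\cS_{3-j}^+(D')\simeq\cS_{3-j}^+(D),
\]
compatibly with the projections to $b$. As $\xi$ and $\eta$ are independent on the kernel $\cS_j(D)$ of that projection, $D'$ is rigid and the dimensions are as claimed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Given a hypersurface $Y$, choose the pencil as in Lemma \ref{lem:pencil}. Define a datum $D_0$ on $S_0$ as follows. Take $z_v=t'$ for $v\in\Sigma$. At $\ell$, take $t'$ if $e(t')$ is odd and a good point otherwise. Take good points at the remaining places.

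Extend $D_0$ to $D_1$ by Lemma \ref{lem:prepare}. Proposition \ref{prop:parity}, applied to a realisation, shows that $\dim\cS_2(D_1)$ is even. After using Lemma \ref{lem:kill}(1) if necessary, we have a rigid extension $D$ with $\dim\cS_j(D)\equiv d_j\bmod2$ for $j=1,2$.

If $\dim\cS_j(D)>d_j$, then $\dim\cS_j(D)\geq d_j+2$. By the bound in Lemma \ref{lem:prepare}, Lemma \ref{lem:kill}(2) applies. After finitely many steps we reach a rigid datum with $\dim\cS_j\leq d_j$ for both $j$.

By Lemma \ref{lem:GT} this datum has a realisation $z\notin Y$, and Lemma \ref{lem:realise} gives $\dim\Sel^{(j)}(z)\leq d_j$. At each place, either $z$ is good or nodal, or it has the local conditions of $t'$ in Lemma \ref{lem:pencil}(1). Hence $\cL_v^{(0)}(z)=\cL_v^{(1)}(z)$ everywhere, and $\Sel^{(0)}(z)=\Sel^{(1)}(z)$.
\end{proof}

\section{Abel--Jacobi maps}

\subsection{Proof of Theorem \ref{thm}}
Take the curves $C_t$ with $t$ as in Proposition \ref{prop:main}. They are Zariski dense in $\mathcal M_3$ by Proposition \ref{prop:family}. Lemma \ref{lem:Sigma} gives (1), and shows that $\kappa(C_t)\neq0$ and that $J(\Q)$ is infinite. Part (2) follows from Lemma \ref{lem:descent}. The $2$-Selmer group of $J$ has dimension at most $7$ and $J(\Q)[2]$ has dimension $6$, which gives (3).

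By (3) we have $H^1_f(\Q,V_2J)=J(\Q)\otimes\Q_2$. This is Conjecture \ref{conj} for $i=1$ and $i=3$. For $i=2$, intersect $\mathrm{Pic}^0(J)$ with a rational divisor representing twice the polarisation. The Abel--Jacobi images of these cycles span the summand $H^1_f(\Q,\theta\wedge V_2J)$. By (2), the Ceresa cycle spans the quotient by this summand. This proves (4). \qed

\begin{remark}
For these curves $\Vp$ is irreducible under every open subgroup of the Galois group, and has four distinct Hodge--Tate weights. It therefore receives no nonzero map from the Tate module of a Jacobian. So the primitive part of $\AJ^2$ factors through the Griffiths group, and Theorem \ref{thm} shows that the image of the Griffiths group spans exactly a line.
\end{remark}

\subsection{Further questions}
The theorem has the following limitations.
\begin{enumerate}
\item It concerns the prime $2$, and a dense but sparse set of curves. Conjecture \ref{conj} remains open for an arbitrary plane quartic.
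\item It determines the image of the Abel--Jacobi map, but not its kernel. The Beilinson--Bloch conjectures predict that $\CH^2(J)_{\hom}$ has rank exactly two for these Jacobians.
\item The same conjectures predict that the $L$-function of $\Vp$ has a simple zero at its centre. We prove nothing about this $L$-function.
\end{enumerate}

\end{document}
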